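# Tsen's theorem and the Graber–Harris–Starr theorem for the Fargues–Fontaine curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fargues' conjecture that the function field of the Fargues–Fontaine curve is $C_1$. We also prove that every smooth projective rationally connected variety over this field has a rational point. Both results rest on a generic smoothness theorem for Banach–Colmez tangent spaces, which gives a Nullstellensatz for the graded period ring.

## 1. Introduction

Let $E/\mathbb Q_p$ be a finite extension, with uniformizer $\pi$ and residue field $\mathbb F_q$. Let $F/\mathbb F_q$ be an algebraically closed field, complete for a nontrivial absolute value. Put
$$P=\bigoplus_{d\ge0}P_d,\qquad P_d=B^{\varphi=\pi^d}.$$
Let $X=\operatorname{Proj}P$ be the Fargues–Fontaine curve [FF] and $K$ its function field.

An *extension* $F'/F$ is always complete and algebraically closed. We write $P',X',K'$ for the corresponding objects, or $P_d(F')$ and $K_{F'}$ when several extensions occur.

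**Previous results.** Fargues [Fa] proved that $\mathrm{Br}(X)=0$ and conjectured that $K$ is $C_1$. He also conjectured that constructible sheaves on $X$ have no étale cohomology in degrees $\geq3$ [Fa, Conj. 3.9]. The best result I know of is due to Bartling [Ba]. For primes $\ell\ne p$ he proved $\mathrm{cd}_\ell(K)\le1$ and the vanishing conjecture. The case $\ell=p$ was left open.

**New results.** The following hold for every $E$ and $F$ as above, including $F=\mathbb C_p^\flat$.

**Theorem A.** *The field $K$ is $C_1$. More precisely, a form of degree $d\ge1$ in $n>d$ variables with coefficients in $P_e$ has a nontrivial zero in $P_{e+2}^{\,n}$.*

**Corollary.** *We have $\mathrm{cd}(K)\le1$, and $H^i_{\text{ét}}(X,\mathcal F)=0$ for every torsion sheaf $\mathcal F$ and every $i\ge3$.*

**Theorem B.** *Every smooth projective geometrically rationally connected variety over $K$ has a $K$-point.*

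**Theorem C.** *Consider a finite system of homogeneous polynomial equations and inequations over $P$, in unknowns of prescribed degrees. If it has a solution in $P'$ for some extension $F'/F$, then it has one in $P$. In particular, a $K$-scheme of finite type with a $K'$-point has a $K$-point.*

**Theorem D.** *For every extension $F'/F$, we have $H^0(X',\Omega^1_{X'/X})=0$.*

Theorem C is not formal: by Gleason [Gl], the Nullstellensatz fails for perfectoid polydiscs over $\mathbb C_p^\flat$.

**Method.** We take our main idea from Howe [Ho]. He differentiates $p$-adic moduli problems and their period maps by evaluating them on nilpotent thickenings of the curve, and proposes to read geometric properties off the resulting Banach–Colmez tangent spaces. We apply this to arbitrary systems of equations over $P$. No theorem of [Ho] is needed.

The Jacobian criterion of Fargues–Scholze [FS, IV.4] and the intersection theorem of Howe–Li [HL] assume positivity or transversality. Theorem D says that positivity is automatic on a resolution of the Zariski closure of any solution. We prove it by repeatedly differentiating the period map of the Harder–Narasimhan filtration of the cotangent bundle.

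We also adapt the algebraicity argument of Bost [Bo] and Bogomolov–McQuillan [BM], Hamilton's idea of an implicit function theorem for exact sequences, and the combs and degenerating covers of [KMM, GHS, dJS].

## 2. Preliminaries

Facts (F1)–(F3) can be found in [FF] and [FS, II.2].

**(F1)** The scheme $X$ is integral, noetherian and regular of dimension one. We have $\mathrm{Pic}\,X=\mathbb Z\cdot\mathcal O(1)$, $H^0(\mathcal O(d))=P_d$ and $P_0=E$. A nonzero $t\in P_1$ has one simple zero, and this identifies closed points with $(P_1\smallsetminus0)/E^\times$. For $d\ge1$, every element of $P_d$ is a product of $d$ elements of $P_1$. The residue fields at closed points are algebraically closed untilts of $F$, and evaluation is Fontaine's map $\theta$.

**(F2)** Every vector bundle is a sum of stable bundles $\mathcal O(\alpha)$, $\alpha\in\mathbb Q$. These are preserved by extension of $F$, and slopes add in tensor products. The space $H^0(\mathcal O(\alpha))$ is zero for $\alpha<0$ and infinite-dimensional over $E$ for $\alpha>0$. We have $H^1(\mathcal O(\alpha))=0$ for $\alpha\ge0$.

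**(F3)** The Gauss norm $\|\sum[a_k]\pi^k\|=\sup|a_k||\pi|^k$ is multiplicative and makes each $P_d$ an $E$-Banach space. The map
$$\Lambda:\mathfrak m_F\to P_1,\qquad \Lambda(a)=\sum_{k\in\mathbb Z}\pi^k[a^{q^{-k}}]$$
is a continuous bijection. The norm $\|\Lambda(a)\|=\max_k|\pi|^k|a|^{q^{-k}}$ increases from $0$ to $\infty$ as $|a|$ increases from $0$ to $1$.

**(F4)** Let $R'$ be a discrete valuation ring containing $\mathbb Q$. Let $R\subset R'$ be a field, or a discrete valuation ring sharing a uniformizer with $R'$. Then $R\to R'$ is regular. By Néron–Popescu desingularization it is a filtered colimit of smooth maps, so $\Omega_{R'/R}$ is torsion-free. By (F1), this applies to the local rings of $X'\to X$.

For a finite tuple $a$ in an extension of $F$, let $F\{a\}$ be the smallest complete algebraically closed subfield containing $F$ and $a$. A vector is *normalized* if its norm lies in $[|\pi|,1]$.

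### Ultrapowers

Fix an ultrafilter on a set $I$; "almost all" and "lim" refer to it. For a Banach space $V$, let $V^*$ be the space of bounded families $(v_i)$ modulo those with $\lim\|v_i\|=0$. The same construction gives an extension $F^*$ of $F$.

**Lemma 2.1.** *(a) We have $P_d(F^*)=P_d(F)^*$, compatibly with norms and products.*

*(b) Every $F\{a\}$ embeds isometrically over $F$ in an ultrapower of $F$.*

*Proof.* (a) The ring map $W_{\mathcal O_E}(\mathcal O_F)^I\to W_{\mathcal O_E}(\mathcal O_{F^*})$ takes limits of Teichmüller coefficients. Since $|\pi|^k\to0$, the norm of the image is the limit of the norms. The series $\Lambda$ converges uniformly on $|a|\le c<1$. Hence
$$\|G(\Lambda(a))\|=\lim\|G(\Lambda(a_i))\|$$
for every homogeneous polynomial $G$ over $E$ and every tuple $a=(a_i)$ in $\mathfrak m_{F^*}$. As $P_1$ generates $P$, this defines multiplicative isometric embeddings $P_d(F^*)\to P_d(F)^*$.

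They are surjective for $d=0$ by local compactness, and for $d=1$ by (F3). For $d>1$, a bounded family is a product of $d$ families in $P_1$, and these can be made bounded by rescaling with powers of $\pi$.

(b) The $F$-points are dense in a Berkovich polydisc over $F$. Choose an ultrafilter of $F$-points converging to the point defined by $a$. The tautological tuple $a^*$ satisfies $|g(a^*)|=|g(a)|$ for all polynomials $g$ over $F$. Thus $F\{a\}\cong F\{a^*\}$. ∎

**Lemma 2.2.** *Let $V,W,U$ be finite sums of spaces $P_d$. Let $\Phi_i:V\to W$ and $\Psi_i:V\to\mathrm{Hom}(W,U)$ be given by polynomials over $P$ of bounded degree with bounded coefficients, and suppose $\Psi_i(x)\Phi_i(x)=0$ identically. Write $\Phi,\Psi$ for their limits. Suppose that $x\in V^*$ satisfies $\Phi(x)=0$, that*
$$V^*\xrightarrow{d\Phi(x)}W^*\xrightarrow{\Psi(x)}U^*$$
*is exact, and that $\Psi(x)$ has closed image. Then $x$ has representatives $x_i$ with $\Phi_i(x_i)=0$ for almost all $i$.*

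*Proof.* Choose any representatives $x_i$. Put $A_i=d\Phi_i(x_i)$ and $B_i=\Psi_i(x_i)$, with limits $A$ and $B$. Apply the open mapping theorem to $B$ and then to $A$. This gives $C\ge1$ such that each $w\in W^*$ admits $v\in V^*$ with $\|v\|\le C\|w\|$ and $\|w-Av\|\le C\|Bw\|$.

Therefore, for almost all $i$, each $w\in W$ admits $v\in V$ with
$$\|v\|\le2C\|w\|,\qquad \|w-A_iv\|\le\max\bigl(2C\|B_iw\|,\tfrac12\|w\|\bigr).\tag{1}$$
Indeed, the limit of normalized counterexamples $w_i$ would contradict the choice of $C$.

There is $C'\ge1$, independent of $i$, such that for $\|y-x_i\|,\|v\|\le\delta\le1$,
$$\|\Psi_i(y)-B_i\|\le C'\delta,\qquad \|\Phi_i(y-v)-\Phi_i(y)+A_iv\|\le C'\delta\|v\|.$$
Take $\delta=1/(4CC')$. Suppose $\|y-x_i\|\le\delta$ and that $w=\Phi_i(y)$ satisfies $2C\|w\|\le\delta$. Since $\Psi_i(y)w=0$, we have $\|B_iw\|\le C'\delta\|w\|$. The vector $v$ in (1) then satisfies $\|\Phi_i(y-v)\|\le\frac12\|w\|$.

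For almost all $i$ we can iterate this, starting at $x_i$. The iteration converges to a zero within distance $2C\|\Phi_i(x_i)\|$ of $x_i$, and these distances have limit zero. ∎

## 3. Points with finite-dimensional tangent space

Let $t\in(P_1')^n$. A *relation* is a homogeneous element $G\in P[T_1,\dots,T_n]$, where $\deg T_j=1$, such that $G(t)=0$. Following [Ho], we define the tangent space using the thickened curve $X'[\epsilon]$, $\epsilon^2=0$:
$$T_t=\{v\in(P_1')^n: G(t+\epsilon v)=0\text{ for every relation }G\}.$$

**Lemma 3.1.** *Let $a$ be a finite tuple in $F'$ that is not contained in $F$. Let $F''/F'$ be an extension of cardinality greater than $2^{\aleph_0}$. Then every neighbourhood of $a$ contains more than $2^{\aleph_0}$ tuples $\iota(a)$, where $\iota:F\{a\}\to F''$ is an isometric $F$-embedding.*

*Proof.* Put $F_j=F\{a_1,\dots,a_j\}$ and take the largest $j$ with $F_j\ne F_{j-1}$. Let $H$ be the completion of $F_{j-1}(a_j)$. If $|z-a_j|<\operatorname{dist}(a_j,F_{j-1})$, then $|z-c|=|a_j-c|$ for all $c\in F_{j-1}$. So $a_j\mapsto z$ defines an isometric embedding $\iota_z:H\to F''$. As $z\to a_j$, we have $\iota_z(h)\to h$ for rational functions $h$, and hence for all $h\in H$.

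Fix $\delta>0$. The separable closure of $H$ is dense in $F_j=F\{a\}$. So there is a tuple $b$ in a finite separable extension $H(\vartheta)$ with $|a-b|<\delta$. By continuity of roots, we can extend the $\iota_z$ so that $\iota_z(\vartheta)\to\vartheta$, and then extend them isometrically to $F\{a\}$. Now $\iota_z(b)\to b$, so $|\iota_z(a)-a|<\delta$ for all $z$ in a small disc. Such a disc has the cardinality of $F''$. ∎

**Proposition 3.2.** *If $\dim_ET_t<\infty$, then $t\in P_1^n$.*

*Proof.* Choose a finite list $G$ of relations whose gradients at $t$ span those of all relations over $\operatorname{Frac}P'$. Its Jacobian is a map of bundles $J:\mathcal O(1)^n\to\bigoplus\mathcal O(e_j)$, and $T_t=H^0(\ker J)$. By (F2), $\ker J$ has slopes $\le0$. Hence the kernel of $J$ on $P_1(F'')^n$ equals $T_t$ for every extension $F''/F'$.

Suppose $t=\Lambda(a)\notin P_1^n$. Take $F''$ as in Lemma 3.1, and write $P_1(F'')^n=T_t\oplus V_0$ with $V_0$ closed. The tuples $\Lambda(\iota(a))$ are zeros of $G$, and $T_t$ has at most $2^{\aleph_0}$ elements. So for every $i\ge1$ there are distinct zeros $t_i',t_i''$ within $1/i$ of $t$ with $t_i'-t_i''\in V_0$.

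Let $v_i\in V_0$ be a normalized multiple of $t_i'-t_i''$. Taylor's formula gives $Jv_i\to0$. For a nonprincipal ultrafilter, the class of $(v_i)$ lies in the kernel of $J$ over $(F'')^*$, which is $T_t$. Thus $v_i$ converges along the ultrafilter to an element of $T_t\cap V_0=0$. This contradicts the normalization. ∎

## 4. Proof of Theorem D

All sheaves in this section are on $X'$. By (F4), $\Omega=\Omega_{X'/X}$ is torsion-free. For a field $K\subset M\subset K'$, let $\Omega_M\subset\Omega$ be the saturated subsheaf with generic fibre $K'\otimes_M\Omega_{M/K}$. Its rank is $\operatorname{trdeg}(M/K)$. We will often use that torsion-free sheaves on $X'$ are flat.

**Proposition 4.1.** *Let $L\subset K'$ be finitely generated over $K$. If $\Omega_L$ is generically spanned by global sections, then $L=K$.*

*Proof.* For each closed point $x$, choose $t_x\in P_1'$ with zero $x$. Fix $x_0$ with $t_0:=t_{x_0}\in P_1$. Choose nonzero generators $g_k$ of $L/K$, and finitely many global forms $\omega_j=\sum c_{jk}\,dg_k$ spanning $\Omega_L$ generically. Let $S_0$ be a finite set of closed points containing all poles of the $g_k$ and the $c_{jk}$.

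Let $x\in S_0$. If $\operatorname{ord}_x$ is trivial on $L$, put $L_x=L$. Otherwise choose $\tau_x\in L^\times$ with $\operatorname{ord}_x\tau_x\ne0$, and put $L_x=L(t_x/t_0)$. This field contains a uniformizer at $x$.

In both cases (F4) applies to $R_x=L_x\cap\mathcal O_x\subset\mathcal O_x$. The image of $\omega_j$ in $\Omega_{\mathcal O_x/R_x}$ is torsion, hence zero. Therefore
$$\omega_j\in\sum\mathcal O_x\,dz\quad\text{for finitely many nonzero }z\in R_x.\tag{2}$$

Let $\Sigma$ be the finite set of all these $z$, $g_k$ and $\tau_x$. Let $S$ consist of $x_0$ and the zeros and poles of the elements of $\Sigma$. Put $t=(t_x)_{x\in S}$. Each $z\in\Sigma$ lies in $E^\times\prod t_x^{\operatorname{ord}_xz}$, so the field $M=K(t_x/t_0:x\in S)$ contains $\Sigma$ and all the $L_x$. By Proposition 3.2, it suffices to prove that $T_t$ is finite-dimensional.

A vector $v\in T_t$ defines a $P$-derivation $D$ with $Dt_x=v_x$, and thus a $K$-derivation $D:M\to K'$. For $z\in\Sigma$,
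$$\frac{Dz}{z}=\sum_{x\in S}\operatorname{ord}_x(z)\,\frac{v_x}{t_x}.$$
The function $v_x/t_x$ has at worst a simple pole at $x$, and no other pole. This has two consequences.

1. If $z\in\Sigma$ is regular at a point, so is $Dz$.
2. If $z\in\Sigma$, $Dz=0$ and $\operatorname{ord}_xz\ne0$, then $v_x\in Et_x$.

By the first consequence, $\langle\omega_j,D\rangle$ is regular outside $S_0$, and by (2) it is also regular on $S_0$. So it lies in $E$.

All these constants vanish on a subspace of $T_t$ of finite codimension, and there $D|_L=0$. Applying the second consequence to $\tau_x$ gives $v_x\in Et_x$ whenever $\tau_x$ is defined. These $v_x$ vanish on a further subspace of finite codimension. On that subspace $D$ kills every $L_x$, hence all of $\Sigma$. The second consequence shows that this subspace lies in $\bigoplus_{x\in S}Et_x$. ∎

To prove Theorem D, it suffices to show $H^0(\Omega_{M_0})=0$ for each finitely generated $M_0/K$.

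### Step 1: the slope filtration

For $M/K$ finitely generated, let $\Omega_M^+$ be the saturation of the subsheaf generated by $H^0(\Omega_M)$. Put $\Omega_M^-=\Omega_M/\Omega_M^+$.

The sheaf $\Omega_M^+$ contains a trivial bundle with torsion quotient, so $H^1(\Omega_M^+)=0$. Thus $H^0(\Omega_M^-)=0$, and every coherent subsheaf of $\Omega_M^-$ has negative slopes. The degrees of such subsheaves are bounded above, so any increasing chain of those of full rank stabilizes. Hence $\Omega_M^-$ is a vector bundle with negative slopes.

### Step 2: the derivative of its period map

Let $M^\sharp\supset M$ be the field of definition of the generic fibre of $\Omega_M^+$ inside $K'\otimes_M\Omega_{M/K}$. Explicitly, choose a transcendence basis $y_1,\dots,y_\rho,z_1,\dots,z_\sigma$ of $M/K$ such that the $dy_i$ form a generic basis of $\Omega_M^-$. Then $\Omega_M^+$ has a generic basis $dz_j-\sum_ic_{ji}\,dy_i$, and $M^\sharp=M(c_{ji})$.

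The exterior derivative induces an $\mathcal O$-linear map
$$\Omega_M^+\to\textstyle\bigwedge^2(\Omega/\Omega_M^+),\qquad dz_j-\sum_ic_{ji}\,dy_i\longmapsto-\sum_idc_{ji}\wedge dy_i.$$
The target has a filtration with torsion-free graded pieces $\bigwedge^2\Omega_M^-$, $(\Omega/\Omega_M)\otimes\Omega_M^-$ and $\bigwedge^2(\Omega/\Omega_M)$. The image in the last piece is zero. The middle piece gives a map
$$\Omega_M^+\otimes(\Omega_M^-)^\vee\to\Omega/\Omega_M,$$
whose generic image is spanned by the $dc_{ji}$. So it lands in $\Omega_{M^\sharp}/\Omega_M$ and is generically onto that sheaf.

Restrict it to a trivial subsheaf $\mathcal O^\sigma\subset\Omega_M^+$. We see that $\Omega_{M^\sharp}/\Omega_M$ receives a generically surjective map from a bundle with positive slopes. The same is then true of the cokernel of $\Omega_M^-\to\Omega_{M^\sharp}^-$. This cokernel therefore has positive degree unless it is zero. The kernel has negative degree unless it is zero. Hence
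$$\deg\Omega_M^-\le\deg\Omega_{M^\sharp}^-\le0,$$
and the first inequality is strict unless $\Omega_M^-\to\Omega_{M^\sharp}^-$ is an isomorphism.

Put $M_{k+1}=M_k^\sharp$. After replacing $M_0$ by some $M_k$, all the maps $\Omega_{M_k}^-\to\Omega_{M_{k+1}}^-$ are isomorphisms. Set
$$M_\infty=\bigcup M_k,\qquad\mathcal N=\bigcup\Omega_{M_k}^+,\qquad\mathcal G=\Omega_{M_\infty}/\mathcal N\cong\Omega_{M_0}^-.$$
Then $\Omega/\mathcal N$ is torsion-free, and $\mathcal G$ is saturated in it.

### Step 3: integrability

Choose $y_1,\dots,y_\rho\in M_0$ whose differentials form a generic basis of $\mathcal G$. Define $K$-derivations $\partial_i$ on $M_\infty$ by
$$dg\equiv\sum_i\partial_i(g)\,dy_i\pmod{\mathcal N}.$$
By construction, $M_{k+1}$ is generated over $M_k$ by the sets $\partial_i(M_k)$. In particular, the $\partial_i$ preserve $M_\infty$.

The forms $dg-\sum\partial_i(g)dy_i$ span $\mathcal N$ generically. The linear map $d:\mathcal N\to\bigwedge^2(\Omega/\mathcal N)$ sends such a form to $-\sum\partial_j\partial_i(g)\,dy_j\wedge dy_i$. So it lands in the saturated subsheaf $\bigwedge^2\mathcal G$. This bundle has no global sections, whereas $\mathcal N$ is generically spanned by global sections. The map is therefore zero, which means that the $\partial_i$ commute.

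Let $L\subset M_\infty$ be their common field of constants.

### Step 4: algebraicity

We claim that $\operatorname{trdeg}(M_\infty/L)=\rho$. This is clear if $\rho=0$, so assume $\rho\ge1$. The $y_i$ are algebraically independent over $L$, because $\partial_iy_j=\delta_{ij}$. Fix $g\in M_\infty$. We must find an algebraic relation over $L$ among $y_1,\dots,y_\rho,g$.

Let $N$ be the degree of an effective divisor bounding the poles of these functions. Let $m_\alpha$ run over their monomials of degree at most $D$, indexed by exponents. There are $R=\binom{D+\rho+1}{\rho+1}$ of them. Let $\mathcal Q=\mathcal O^R$. On its generic fibre define linear forms
$$e_\nu(Q)=\sum_\alpha Q_\alpha\,\partial^\nu m_\alpha\qquad(\nu\in\mathbb N^\rho).$$
Let $\mathrm{Fil}^k\subset\mathcal Q$ be the subbundle on which $e_\nu=0$ for all $|\nu|<k$. Then $\operatorname{rank}(\mathcal Q/\mathrm{Fil}^k)\le k^\rho$, and $\mathrm{gr}^0$ is a line bundle of degree at most $DN$.

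Let $\nabla:\mathcal Q\to(\Omega/\mathcal N)\otimes\mathcal Q$ differentiate the coefficients. For $Q\in\mathrm{Fil}^k$ and $|\nu|<k$, differentiating $e_\nu(Q)=0$ gives
$$(1\otimes e_\nu)(\nabla Q)=-\sum_ie_{\nu+1_i}(Q)\,dy_i.$$
Thus $\nabla\mathrm{Fil}^k\subset(\Omega/\mathcal N)\otimes\mathrm{Fil}^{k-1}$, and $\nabla$ induces $\mathcal O$-linear injections
$$\mathrm{gr}^k\hookrightarrow\mathcal G\otimes\mathrm{gr}^{k-1}\qquad(k\ge1).$$
The formula proves these assertions generically. They hold everywhere because the subsheaves involved are saturated.

Let $-c<0$ be the largest slope of $\mathcal G$. By induction, the slopes of $\mathrm{gr}^k$ are at most $DN-ck$. Suppose that $\mathrm{Fil}^k=0$ for large $k$, and put $k_0=\lfloor(R/2)^{1/\rho}\rfloor$. The pieces with $k\ge k_0$ have total rank at least $R/2$, so
$$0=\deg\mathcal Q\le R\,(DN-ck_0/2).$$
This is false for large $D$, since $k_0$ grows like $D^{1+1/\rho}$.

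So for large $D$ the equations $e_\nu(Q)=0$, for all $\nu$, have a nonzero solution. They have coefficients in $M_\infty$, so there is a nonzero solution over $M_\infty$. The space of such solutions is stable under the $\partial_i$, because
$$\partial_i(e_\nu(Q))=e_\nu(\partial_iQ)+e_{\nu+1_i}(Q).$$
Take a nonzero solution with minimal support and with one coefficient equal to $1$. Then $\partial_iQ=0$ for all $i$, so its coefficients lie in $L$. The equation $e_0(Q)=0$ is the required relation.

### Step 5: conclusion

Choose a finitely generated extension $L_1\subset L$ of $K$ such that $M_0L_1$ is finite over $L_1(y_1,\dots,y_\rho)$. The $\partial_i$ preserve the latter field, and hence its finite extension $M_0L_1$. By Step 3, $M_\infty=M_0L_1$. Therefore $M_\infty$ and its subfield $L$ are finitely generated over $K$.

We have $\Omega_L\subset\mathcal N$. Both are saturated, and by Step 4 both have rank $\operatorname{trdeg}(M_\infty/K)-\rho$. So $\Omega_L=\mathcal N$, which is generically spanned by global sections. Proposition 4.1 gives $L=K$. Hence $\mathcal N=0$, and $H^0(\Omega_{M_0})=0$. ∎

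Proposition 4.1, applied to finite extensions, also shows that $K$ is algebraically closed in $K'$.

## 5. Lifting solutions

**Proposition 5.1.** *Let $F_1/F$ be an extension and $F'=F_1^*$ an ultrapower. Let $u=(u_0,\dots,u_r)$, with $u_j\in P'_{d_j}$, satisfy a finite system $G=0$ of homogeneous equations over $P$.*

*(a) The tuple $u$ has representatives over $F_1$, almost all of which satisfy $G=0$.*

*(b) If $u_0\in P_1'\smallsetminus P_1$, then the representatives of $u_0$ can be prescribed arbitrarily.*

*Proof.* Let $\mathbb A$ be the total space of $\bigoplus\mathcal O(d_j)$ over $X$. View $u$ as a morphism $X'\to\mathbb A$, and take the reduced closure of its image. This is an integral excellent $\mathbb Q$-scheme on which $G$ vanishes. By [Te], it has a regular blow-up $\mathcal Z$. Embed $\mathcal Z$ in $\mathbb A\times\mathbb P^n$.

By the valuative criterion, $u$ lifts to a dominant morphism $s:X'\to\mathcal Z$. Write $s=(u,v)$, where $v\in(P_N')^{n+1}$ has no common zero.

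*Positivity.* By (F4), $\mathcal Z'=\mathcal Z\times_XX'$ is regular. A section of a regular scheme of finite type over a Dedekind scheme lies in the smooth locus [BLR, 3.1, Prop. 2]. So $\mathcal Z'/X'$ is smooth along $s$.

In characteristic zero, dominance implies that the vector bundle $\mathcal W=s^*\Omega_{\mathcal Z/X}$ injects into $\Omega_{X'/X}$. By Theorem D, its slopes are negative. In case (a), put $\mathcal T=\mathcal W^\vee$.

In case (b), $u_0/t_0$ is transcendental over $K$ for nonzero $t_0\in P_1$. So $du_0:\mathcal O(-1)\to\mathcal W$ is injective. Every subsheaf of $\mathcal W$ containing its image has degree at most $-1$. Hence $\mathcal W/\mathcal O(-1)$ is torsion-free, with slopes $\le0$. Thus $\mathcal Z'$ is smooth along $s$ over the total space of $\mathcal O(1)$. In this case, put $\mathcal T=(\mathcal W/\mathcal O(-1))^\vee$, the relative tangent bundle along $s$.

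In both cases $H^1(\mathcal T)=0$.

*Equations.* Present the ideal sheaf of $\mathcal Z$ by sums of negative powers of $\mathcal O_X(1)\boxtimes\mathcal O_{\mathbb P^n}(1)$. This gives a column $f$ of equations and a matrix $R$ of syzygies, both polynomial over $P$, with $Rf=0$. Let $J$ be the Jacobian of $f$ at $s$, omitting the variable $u_0$ in case (b). We get a complex of sums of line bundles of nonnegative degree,
$$\mathcal A\xrightarrow{J}\mathcal B\xrightarrow{R(s)}\mathcal C.$$
The cokernel of the transpose of $R(s)$ is the conormal bundle of $\mathcal Z'$ along $s$. So $R(s)$ has constant rank, and its kernel is the normal bundle. By smoothness, $J$ surjects onto this kernel. By the Euler sequence, $\ker J$ is an extension of $\mathcal T$ by $\mathcal O$. Hence $H^1(\ker J)=0$, and the complex of global sections is exact.

The normal bundle is a quotient of $\mathcal A$, so its $H^1$ vanishes. The image of $R(s)$ on global sections is therefore the kernel of $H^0(\mathcal C)\to H^0(\operatorname{coker}R(s))$. Embedding the vector bundle $\operatorname{coker}R(s)$ in a sum of line bundles shows that this kernel is closed.

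Now apply Lemma 2.2 over $F_1$ to $f$ and $R$. In case (b), first substitute the prescribed representatives of $u_0$. We obtain representatives of $(u,v)$ satisfying $f=0$, almost all with nonzero $v$-component. They define $K_{F_1}$-points of $\mathcal Z$, so they satisfy $G=0$. ∎

**Proof of Theorem C.** By (F1) and (F3), a solution is defined over some $F\{a\}$. By Lemma 2.1 it is therefore defined over an ultrapower of $F$. Apply Proposition 5.1(a) with $F_1=F$. The inequations hold for almost all representatives because they hold in the limit.

For the last assertion, write the affine coordinates of a $K'$-point as quotients of elements of some $P_N'$, and clear denominators. ∎

**Corollary 5.2.** *A map $A$ between finite sums of spaces $P_d$, given by a matrix over $P$, has closed image.*

*Proof.* Otherwise there is a bounded sequence $v_i$ with $Av_i\to0$ and $\operatorname{dist}(v_i,\ker A)\ge1$. Its class in a nonprincipal ultrapower contradicts Proposition 5.1(a). ∎

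## 6. Proof of Theorem A

Let $f$ be the given form. Put $N=e+2$ and $m=dN+e+1$, so that $m<nN$. By Theorem C, it suffices to find a nontrivial zero in $(P_N')^n$ for some extension $F'$.

Choose $t_1,\dots,t_N\in P_1$ with distinct zeros, and a nonzero $\varpi\in\mathfrak m_F$. For $z=(z_{ij})\in\mathcal O_{F'}^{nN}$, put
$$v_i(z)=\sum_{j=1}^N\Lambda(\varpi z_{ij})\prod_{k\ne j}t_k\in P_N'.$$
If $v(z)=0$, then each $\Lambda(\varpi z_{ij})$ vanishes at the zero of $t_j$. It then lies in $Et_j$, and so $z_{ij}\in F$. Thus it suffices to find $z\notin F^{nN}$ with $f(v(z))=0$. As $f(v(z))$ has degree $m-1$, it is enough to make it vanish at $m$ distinct closed points.

Choose $m$ closed points of $X$, with corresponding untilts $C_1,\dots,C_m$. Evaluating $f(v(z))$ above the $l$-th point gives a function
$$h_l\in C_l\langle z^{1/p^\infty}\rangle,\qquad h_l(0)=0.$$
Indeed, $\theta(\Lambda(\varpi z_{ij}))$ is the convergent series $\sum_k\pi^k((\varpi z_{ij})^{q^{-k}})^\sharp$. Tilting identifies the Berkovich spectra of all these algebras with the closed unit polydisc $\mathbb D$ of dimension $nN$ over $F$.

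Let $\Sigma\subset\mathbb D$ be the compact set of points at which some coordinate projects to the Gauss point of the unit disc. Fix $\varepsilon>0$. Scholze's approximation lemma [Sc, Cor. 6.7] gives $g_l\in F\langle z^{1/p^\infty}\rangle$ with
$$\max(|g_l|,\varepsilon)=\max(|h_l|,\varepsilon)\quad\text{on }\mathbb D.$$
After changing $g_l$ by elements of norm at most $\varepsilon$, we may assume that $g_l\in F[z^{1/p^k}]$ and $g_l(0)=0$.

By Krull's theorem, $A=F\langle z\rangle/(g_1^{p^k},\dots,g_m^{p^k})$ has positive dimension. Its reduction $\widetilde A$ has the same dimension and is finite over $\widetilde F[z]$ [BGR, §6.3]. So some coordinate is transcendental over $\widetilde F$ at a generic point of $\operatorname{Spec}\widetilde A$. The reduction map is surjective [Be, Prop. 2.4.4], and a preimage of this generic point lies in $\Sigma$. At that point all $|h_l|\le\varepsilon$.

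By compactness, the $h_l$ have a common zero in $\Sigma$. A completed algebraic closure of its residue field supplies $F'$ and $z$. ∎

**Proof of the Corollary.** A $C_1$ field and its algebraic extensions have cohomological dimension at most one. Let $j:\operatorname{Spec}K\to X$ be the generic point. For a torsion Galois module $M$, we have $R^ij_*M=0$ for $i\ge2$, and $R^1j_*M$ is supported on closed points. Sheaves supported on closed points are acyclic, since the residue fields are algebraically closed. The Leray spectral sequence gives $H^i(X,j_*M)=0$ for $i\ge3$. Finally, the kernel and cokernel of $\mathcal F\to j_*j^*\mathcal F$ are supported on closed points. ∎

## 7. Proof of Theorem B

An element $a$ of an extension of $F$ has *radius* $r\in(0,1)$ if $|a-b|=\max(r,|b|)$ for all $b\in F$. Then $a\notin F$, and $r$ determines the pair $(F\{a\},a)$ up to isomorphism. Fix an extension $F_1$ containing an element $a_r$ of each radius $r$, and put $\mu_r=\Lambda(a_r)$.

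**Proposition 7.1.** *Let $W\subset\mathbb P^1_K\times\mathbb P^n_K$ be closed, and let $\tau\in P_k$ and $\lambda\in P_{k+1}$ be nonzero. Suppose that for some $r$ the fibre of $W$ over $(\lambda:\tau\mu_r)$ has a $K_{F_1}$-point. Then the fibre over $(0:1)$ has a $K$-point.*

*Proof.* Let $f$ be bihomogeneous equations for $W$, each with coefficients in a single graded piece of $P$. Write the given point with coordinates in $P_N(F_1)$. Let $I\subset(0,1)$ be the set of $r$ for which
$$f(\lambda,\tau\mu_r;v)=0$$
has a nonzero solution $v\in P_N(F_1)^{n+1}$. By Theorem C over $F\{a_r\}$, this condition can be tested with any element of radius $r$ in any extension.

Let $r_i\to r$ in $(0,1)$, and take a nonprincipal ultrafilter on $\mathbb N$. Then $(a_{r_i})\in F_1^*$ has radius $r$. If all $r_i\in I$, the limit of normalized solutions shows that $r\in I$. If $r\in I$, Proposition 5.1(b) shows that $r_i\in I$ for almost all $i$. So $I$ is closed, open and nonempty, and hence $I=(0,1)$.

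Now let $r_i\to1$, with normalized solutions $v_i$. Choose $c_i\in E^\times$ such that $c_i\mu_{r_i}$ is normalized. Then $c_i\to0$ by (F3). The limit of the equations $f(c_i\lambda,\tau c_i\mu_{r_i};v_i)=0$ gives a point over $(0:1)$, defined over an extension. Apply Theorem C. ∎

Let $Z$ be as in Theorem B. We may assume $\dim Z>0$.

### Step 1: a pencil

There is a very free rational curve in $Z$ over some finite extension $L=K[w]/(\alpha_0)$ [Ko, IV.3.9]. We may assume $\delta=[L:K]>1$. Choose $\alpha_1\in K[w]$ of degree $\delta$ with $\delta$ distinct roots in $K$.

The equation $\alpha_0(w)+T\alpha_1(w)=0$ defines a degree $\delta$ cover of the $T$-line, étale over $0$ and $\infty$. Over the étale locus, take the Weil restriction of the constant family $Z$. Compactify it to a flat morphism $W\to\mathbb P^1_K$ with $W$ smooth and projective.

The geometric generic fibre is rationally connected, and
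$$W_0=\operatorname{Res}_{L/K}Z_L,\qquad W_\infty=Z^\delta.$$
By adjunction, $W_0$ contains a very free curve $g:\mathbb P^1_K\to W_0$. It suffices to verify the hypothesis of Proposition 7.1 for $W$, where $(0:1)$ is $T=\infty$.

Choose an embedding $W\subset\mathbb P^n_K$ for which the closure $\mathcal W_0\subset\mathbb P^n_X$ of $W_0$ is regular. To obtain one, start with any embedding and resolve the closure by a blow-up centred in closed fibres [Te]. Then blow up the ambient space in the same centre and embed the result in a projective space over $X$.

### Step 2: a positive section of $\mathcal W_0$

The map $g$ extends to $\mathbb P^1_X$ outside finitely many closed points. Choose a constant section $c\in\mathbb P^1(E)$ avoiding them. Let $U$ be the open set on which $g$ is defined and lands in the smooth locus of $\mathcal W_0/X$. It contains all fibres outside a finite set $\Delta\subset X$. It also contains $c$, because $\mathcal W_0$ is regular.

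The bundle $\mathcal E=g^*(T_{\mathcal W_0/X}\oplus\mathcal O_{\mathbb P^n}(1))$ is ample on $\mathbb P^1_K$. After clearing denominators, there are an integer $j$ and a generically bijective map
$$\bigl(\mathcal O_X(-j)\boxtimes\mathcal O_{\mathbb P^1}(1)\bigr)^{\oplus\operatorname{rank}\mathcal E}\to\mathcal E\quad\text{on }U.$$
Infinitely many maps $h:X\to\mathbb P^1$ of degree greater than $j$ agree with $c$ on $\Delta$. Choose one whose generic point avoids the degeneracy locus of the displayed map. Then $h^*\mathcal E$ has positive slopes. So $\sigma=g\circ h$ satisfies
$$H^1(X,\sigma^*T_{\mathcal W_0/X})=0,\qquad N:=\deg\sigma^*\mathcal O_{\mathbb P^n}(1)\ge1.$$

### Step 3: a flat model

The family $W$ gives a map from $\mathbb P^1_K$ to a Hilbert scheme of $\mathbb P^n$. Write it in projective coordinates as $(p_\nu(T))$, with $p_\nu\in K[T]$ not all vanishing at $0$. It extends over the fibres of $\mathbb P^1_X$ outside a finite set $\Delta'$. Choose $\tau\in P_k$ vanishing exactly on $\Delta'$, to high order.

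Let $S$ be the ruled surface over $X$ with homogeneous coordinates $\xi_0,\xi_1$ and line bundles $\mathcal O(a,b)$ such that
$$H^0(S,\mathcal O(a,b))=\bigoplus_{j=0}^bP_{a+jk}\,\xi_0^{b-j}\xi_1^j.$$
The bundle $\mathcal O(1,1)$ is ample, and $H^1(S,\mathcal O(a,b))=0$ for $a\ge0$ and $b\ge-1$. Put $T=\tau\xi_1/\xi_0$ and $H=\{\xi_1=0\}\cong X$.

At $x\in\Delta'$, scale the $p_\nu$ so that $\min_\nu\operatorname{ord}_xp_\nu(0)=0$. If $\tau$ vanishes to high enough order, all the $p_\nu(T)$ are regular at the point of $H$ over $x$, and one of them is a unit there.

So $W$ extends to a flat family $\mathcal W$ over an open subset of $S$ containing $H$ and all fibres outside $\Delta'$. By flatness, $\mathcal W|_H=\mathcal W_0$. In particular, $\mathcal W/S$ is smooth along $\sigma$.

### Step 4: a comb

Over $\overline K$, the family $W\to\mathbb P^1$ has a section through any two points in distinct smooth fibres ([GHS] and [Ko, IV.6.10]). Take the first point to be $\sigma\in W_0(K)$. Since $\overline K$ is uncountable, some family of sections through $\sigma$ dominates a second smooth fibre. Generic smoothness then gives a section through $\sigma$ on which $T_{W/\mathbb P^1}$ is ample. It lies in the smooth locus, because $W$ is smooth. Let $b\ge0$ be its degree in $\mathbb P^n$.

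Spread this section out over a finite cover of an open subset of $X$. The residue fields of $X$ at closed points are algebraically closed. So for all but finitely many closed points $x$, we get a section of $\mathcal W$ over the fibre $S_x$ that passes through $\sigma(x)$ and has the same properties.

Choose $\lambda\in P_{k+1}$ with simple zeros at such points. Put $Q=\lambda\xi_1\in H^0(S,\mathcal O(1,1))$. The divisor $\Gamma=\{Q=0\}$ is the union of $H$ and $k+1$ fibres. Our sections glue to a section $\gamma:\Gamma\to\mathcal W$ in the smooth locus of $\mathcal W/S$. The ideal of $H$ in $\Gamma$ is $\mathcal O(-1)$ on each of these fibres. Hence
$$H^1(\Gamma,\mathcal O_\Gamma)=H^1(\Gamma,\gamma^*T_{\mathcal W/S})=0.\tag{3}$$

Put $\mathcal L=\mathcal O(N,b)$. Line bundles on $\Gamma$ are determined by their degrees on the components, so $\gamma^*\mathcal O_{\mathbb P^n}(1)\cong\mathcal L|_\Gamma$. Sections of $\mathcal L|_\Gamma$ extend to $S$, since $H^1(S,\mathcal O(N-1,b-1))=0$. Thus $\gamma$ is given by some $y\in H^0(S,\mathcal L)^{n+1}$. All these statements persist after extending $F$.

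### Step 5: smoothing the comb

As in Proposition 5.1, choose equations $f$ and syzygies $R$ for the closure of $\mathcal W$ in $S\times\mathbb P^n$. Since $f(y)$ vanishes on $\Gamma$, we have $f(y)=Qz$ for some $z$. Treating $y$ and $z$ as variables, define
$$\Phi_Q(y,z)=\bigl(f(y)-Qz,\ R(y)z\bigr),\qquad\Psi_Q(y,z)(w,w')=R(y)w+Qw'.$$
These are polynomial maps between finite sums of spaces $P_d$. They satisfy $\Psi_Q\Phi_Q=0$ identically, for any $Q$. Our pair $(y,z)$ is a zero of $\Phi_Q$.

We check the hypotheses of Lemma 2.2 at this zero, over any extension of $F$. The image of $\Psi_Q$ is closed by Corollary 5.2.

For exactness, suppose $R(y)w+Qw'=0$. Then $w|_\Gamma$ is a section of the normal bundle of $\mathcal W$ along $\gamma$. The Jacobian $df(y)$ maps $\mathcal L^{\oplus(n+1)}|_\Gamma$ onto this bundle, and its kernel is an extension of $\gamma^*T_{\mathcal W/S}$ by $\mathcal O_\Gamma$. By (3) and the extension property in Step 4, there are $\dot y,\dot z$ on $S$ with
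$$w=df(y)\dot y-Q\dot z.$$
The difference $(w,w')-d\Phi_Q(\dot y,\dot z)$ has the form $(0,w'')$ and is killed by $\Psi_Q$. So $Qw''=0$, and $w''=0$. This proves exactness.

Now take $r_i\to0$ and $Q_i=\lambda\xi_1-\mu_{r_i}\xi_0$, so that $Q_i\to Q$. Lemma 2.2 over $F_1$ gives $(y_i,z_i)$, with limit $(y,z)$, such that $f(y_i)=Q_iz_i$ for almost all $i$. Substitute $(\xi_0,\xi_1)=(\lambda,\mu_{r_i})$. Provided $y_i(\lambda,\mu_{r_i})\ne0$, we obtain a $K_{F_1}$-point of $W$ over $(\lambda:\tau\mu_{r_i})$.

Suppose instead that $y_i(\lambda,\mu_{r_i})=0$ for almost all $i$. As $\mu_{r_i}\notin P_1$, it has no common zero with $\lambda$, so $\{Q_i=0\}$ is a section of $S$. Hence $y_i=Q_iy_i'$. Once $\|\mu_{r_i}\|<\|\lambda\|$, we have $\|y_i'\|=\|y_i\|/\|\lambda\|$ for the maximum norm on coefficients. So the $y_i'$ are bounded, and in the limit $Q$ divides $y$. This is impossible, since $y$ has no common zero on $\Gamma$.

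Proposition 7.1 therefore applies. It gives a $K$-point of $W_\infty=Z^\delta$, and hence of $Z$. ∎
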